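\documentclass[12pt]{article}
\parskip=\medskipamount
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\ve{\varepsilon}
\def\mes{\operatorname{mes}}

\begin{document}
\title{Moebius Schr\"odinger: growth at all scales and point spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf (1).} Fix $\lambda\neq0$ and let $H=\Delta+\lambda\mu$ act on $\ell^2(\mathbb Z_+)$, where $\mu$ is the Moebius function. The eigenvalue equation is
\[
\psi_{n+1}+\psi_{n-1}+\lambda\mu(n)\psi_n=E\psi_n\qquad(n\ge1).\tag{1.1}
\]
Let $\psi^t$ be the solution with $\psi_0^t=t$, $\psi_1^t=1$, and put $\psi=\psi^0$. The boundary condition $\psi_0=t\psi_1$ corresponds to the operator $H_t=H+t\langle\delta_1,\cdot\rangle\delta_1$. Bourgain \cite{B1} showed that
\[
\limsup_{n\to\infty}\frac{\log^+|\psi_n|}{n}>0\tag{1.2}
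\]
for almost every $E$, and asked about Anderson localization. We know of no later improvement. Since (1.2) concerns only a subsequence of scales, it does not produce square summable solutions. We prove a bound at every scale. Set
\[
\Phi_C(n)=\frac{n}{(\log n)^{C\log\log\log n}}.
\]

\begin{theorem}
For almost every $E$ there are $C=C(\lambda,E)$ and a solution $u\ne0$ of (1.1) such that, for all large $n$,
\[
\log|\psi_n|\ge\Phi_C(n),\qquad |u_n|\le n^C/|\psi_n|.\tag{1.3}
\]
\end{theorem}

\begin{theorem}
For almost every $t$, the operator $H_t$ has pure point spectrum. Each eigenfunction $u$ satisfies $|u_n|\le e^{-\Phi_C(n)}$ for some $C$ and all large $n$.
\end{theorem}

The long runs of zeros of $\mu$ place $[-2,2]$ in the essential spectrum, so these eigenvalues are dense in $[-2,2]$. One cannot replace `almost every $t$' by `every $t$': for a dense $G_\delta$ set of $t$ there is no eigenvalue in $[-2,2]$, by \cite{G2}, \cite{DMS}.

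At large coupling the rate is exponential, apart from a small set of energies.

\begin{theorem}
There is an absolute constant $c>0$ such that, if $|\lambda|$ is large enough, there is a set $\mathcal B\subset\mathbb R$ with $\mes\mathcal B\le|\lambda|^{-c}$ and the following properties. If $E\notin\mathcal B$, then $|\psi_n|\ge e^{2n}$ for all large $n$. For almost every $t$, all eigenfunctions of $H_t$ with eigenvalue outside $\mathcal B$ are $O(e^{-n})$.
\end{theorem}

We also reduce the exceptional set in (1.2) itself. Let
$h(x)=x^{1-(\log\log1/x)^{-2}}$, which exceeds $x(\log 1/x)^A$ for any $A$ when $x$ is small.

\begin{theorem}
For every $\lambda\neq0$ and every $t$, the solution $\psi^t$ satisfies (1.2) for all $E$ outside a set of zero Hausdorff $h$-measure. The spectral measure of $H_t$, and in particular that of $H$, is carried by such a set.
\end{theorem}

These results fall short of Anderson localization for $H$ in two respects. We do not obtain exponential decay at almost every energy, and we do not decide whether the spectrum is pure point for a prescribed $t$, such as $t=0$. In (6) we show that some loss in the rate is real: for small $\lambda$, one can change the signs of $\mu$ so that Theorems 1 and 2 persist while exponential localization fails for every $t$.

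The proof in \cite{B1} combines Kotani theory, Remling's theorem \cite{R} and an energy elimination lemma from \cite{B2}, and uses only the zeros of $\mu$. We replace the first two by an explicit construction of barriers, based on the identity $\mu(qn)=-\mu(n)$ for primes $q\nmid n$. Lemma 1 replaces the third. Deriving point spectrum from barriers and weak $L^1$ bounds goes back to Gordon \cite{G1} and Kirsch, Molchanov and Pastur \cite{KMP}; such bounds also underlie the fractional moment method \cite{AM}. The last step, spectral averaging, is due to Kotani \cite{K} and Simon and Wolff \cite{SW}. Forcing zeros of $\mu$ by congruences modulo prime squares is classical; see \cite{KMPT} for its use in a discrepancy problem.

\bigskip
\noindent
{\bf (2).} In this part $V$ is any real potential. For an interval $I=[a,b]\subset\mathbb Z_+$, let $H_I$ be the restriction of $\Delta+V$ to $I$. Put $P_I(E)=\det(E-H_I)$, $P_\emptyset=1$, and
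$A(x)=\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)$. The transfer matrix is
\[
M_I=A(E-V_b)\cdots A(E-V_a)=
\begin{pmatrix}P_{[a,b]}&-P_{[a+1,b]}\\P_{[a,b-1]}&-P_{[a+1,b-1]}\end{pmatrix},\tag{2.1}
\]
where the last entry is $0$ if $a=b$. For $V=\lambda\mu+t\delta_1$ we have $\psi^t_{N+1}=P_{[1,N]}$. If $x\in I$ and $I_-,I_+$ are the parts of $I$ to the left and right of $x$, Cramer's rule gives
\[
(E-H_I)^{-1}(x,x)=P_{I_-}P_{I_+}/P_I.\tag{2.2}
\]

\begin{lemma}
Let $I_1,\dots,I_r$, $r\ge1$, be subintervals of $[1,N]$, any two separated by at least one site. If $J\subset\mathbb R$, $\mes J\le1$ and $s\ge0$, then
\[
\mes\Big\{E\in J:\ \log|P_{[1,N]}|<\sum_{i=1}^r\log\|M_{I_i}\|-(s+3)r\Big\}\le3e^{-s/22}.
\]
\end{lemma}

\begin{proof}
The function (2.2) has the form $g(E)=\sum w_j/(E-E_j)$ with $w_j\ge0$ and $\sum w_j=1$. Boole's identity \cite{Bo} states that $\mes\{|g|>y\}=2/y$ for such $g$ and $y>0$. Call $X=\log^+|g|$ an error term. Then
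\[
\int_Je^{X/2}\,dE\le1+\int_1^\infty2y^{-2}\,dy=3.\tag{2.3}
\]
We disregard the finitely many zeros of the determinants. By (2.2),
\[
\log|P_I|\ge\log|P_{I_-}|+\log|P_{I_+}|-X.\tag{2.4}
\]
Applying this at endpoints to the entries of (2.1), we get
\[
\log|P_I|\ge\log\|M_I\|-\log2-X_1-X_2-X_3\tag{2.5}
\]
with at most three error terms.

Delete from $[1,N]$, one at a time, the at most $2r$ sites adjacent to the $I_i$, using (2.4) each time. At most $2r+1$ intervals remain, among them the $I_i$. Apply (2.5) to each, and use $\|M_I\|\ge1$ for those not among the $I_i$. This gives
\[
\log|P_{[1,N]}|\ge\sum_i\log\|M_{I_i}\|-3r-\Sigma,
\]
where $\Sigma$ is a sum of at most $11r$ error terms. By (2.3) and convexity, $\int_Je^{\Sigma/(22r)}dE\le3$. The lemma follows from Markov's inequality.
\end{proof}

\bigskip
\noindent
{\bf (3).} We now look for many intervals on which $\|M_I\|$ is large. Let $\mathcal N=\{2\cos\pi x:x\in\mathbb Q\}$. In this part and the next, constants may depend on $\lambda$ and on a reference energy $E_0\notin\mathcal N$.

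For $E=2\cos k$, $0<k<\pi$, and $\ve\in\{0,\pm1\}$, a direct computation gives
\[
YA(E-\lambda\ve)Y^{-1}=B_\ve R_k,\quad
Y=\begin{pmatrix}1&-\cos k\\0&\sin k\end{pmatrix},\quad
B_\ve=\begin{pmatrix}1&\ve\beta\\0&1\end{pmatrix}.\tag{3.1}
\]
Here $\beta=-\lambda/\sin k$ and $R_k$ is the rotation by $k$.

Given positive integers $q,g_1,\dots,g_K$, put $z_i=g_1+\dots+g_i$. For $\ve\in\{0,\pm1\}^K$, consider the potential on $[1,qz_K]$ that equals $\lambda\ve_i$ at $qz_i$ and vanishes elsewhere. Its transfer matrix $\Pi(q,g,\ve)$ satisfies
\[
Y\,\Pi(q,g,\ve)\,Y^{-1}=B_{\ve_K}R_{qg_Kk}\cdots B_{\ve_1}R_{qg_1k}.\tag{3.2}
\]
Write $|\ve|=\sum|\ve_i|$. The next lemma says that no choice of signs can suppress growth for several dilations $q$ at once.

\begin{lemma}
Let $E_0\in(-2,2)\setminus\mathcal N$. There are an open interval $J\ni E_0$ of length at most $1$, primes $q_1,\dots,q_m$ with $q_{a+1}\ge3q_a$, and an integer $G$ with the following property. Put $q_*=q_1\cdots q_m$. For every large $K$ there are $g_1,\dots,g_K\in\{q_*,2q_*,\dots,Gq_*\}$ and a set $\mathcal E_K$ of measure at most $e^{-K}$ such that
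\[
\sum_{a=1}^m\log\|\Pi(q_a,g,\ve)\|\ge8|\ve|-3K\tag{3.3}
\]
for all $E\in J\setminus\mathcal E_K$ and all $\ve\in\{0,\pm1\}^K$.
\end{lemma}

\begin{proof}
Let $E_0=2\cos k_0$ and $v(\theta)=(\cos\theta,\sin\theta)$. Since $B_{\pm1}$ preserves area, $\|B_{\pm1}v(\theta)\|^{-2}$ has mean $1$ in $\theta$. It is not constant, so $\|B_{\pm1}v(\theta)\|^{-1}$ has mean less than $1$. Hence there are real trigonometric polynomials $F_\pm$, of degree at most $D$ and mean at most $\rho<1$, such that
\[
\|B_{\pm1}v(\theta)\|^{-1}<F_\pm(\theta)
\]
for all $\theta$ at $E=E_0$. This remains true for $E$ near $E_0$.

Choose $m$ with $\rho^m<e^{-9}$ and primes with $q_{a+1}\ge(2D+3)q_a$. Then $\sum n_aq_a=0$ has no nontrivial integer solution with all $|n_a|\le D$. So $\prod_aF_\pm(q_a\theta+\varphi_a)$ is a trigonometric polynomial in $\theta$ with constant term at most $\rho^m$. Its degree and coefficients are bounded uniformly in the phases $\varphi_a$.

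Average it over $\theta=jq_*k_0$, $1\le j\le G$. As $k_0/\pi$ is irrational, the nonconstant terms contribute $o(1)$ when $G\to\infty$. Fix $G$ large, and then $J$ small. By continuity in $k$,
\[
\frac1G\sum_{j=1}^G\prod_{a=1}^m\|B_{\pm1}R_{q_ajq_*k}\,v_a\|^{-1}\le e^{-8}\tag{3.4}
\]
for all $E\in J$ and all unit vectors $v_1,\dots,v_m$. With $B_0$ in place of $B_{\pm1}$, the left side equals $1$.

Take the $g_i$ independent and uniform in $\{q_*,\dots,Gq_*\}$. Apply the $m$ products (3.2) to a fixed unit vector, and use (3.4) at step $i$ conditionally on $g_1,\dots,g_{i-1}$. This yields
\[
\mathbb E\prod_a\|\Pi(q_a,g,\ve)\|^{-1}\le Ce^{-8|\ve|},
\]
where $C$ accounts for the conjugation by $Y$. By Fubini's theorem, some choice of $g$ satisfies
\[
\int_J\sum_\ve e^{8|\ve|}\prod_a\|\Pi(q_a,g,\ve)\|^{-1}dE\le C3^K.
\]
Outside a set of measure $e^{-K}$, the integrand is at most $C(3e)^K\le e^{3K}$. This proves (3.3).
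\end{proof}

We do not know the signs of $\mu$ on a given pattern, but multiplicativity makes the same signs occur in all $m$ dilations.

\begin{lemma}
Let $V=\lambda\mu$ and $E_0\in\mathbb R\setminus\mathcal N$. There are an open interval $J\ni E_0$ of length at most $1$ and constants $c_0,C_0>0$ with the following property. For every large $K$ and every $N\ge K^{C_0K}$ there are $r\ge NK^{-C_0K}$ intervals $I_1,\dots,I_r\subset[2,N]$, any two separated by at least one site, such that
\[
\sum_{i=1}^r\log\|M_{I_i}(E)\|\ge c_0Kr\tag{3.5}
\]
for all $E\in J$ outside a set of measure at most $e^{-K}$.
\end{lemma}

\begin{proof}
Suppose first that $|E_0|<2$. Use the data of Lemma 2 and put $L=q_mz_K=O(K)$. To each pair $(a,j)$ with $1\le j\le q_az_K$ and $j\notin\{q_az_1,\dots,q_az_K\}$, assign its own prime $p_{a,j}>L$. There are $O(K)$ pairs, so we may take all these primes below $K^2$. The congruences
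\[
n\equiv1\pmod{q_*},\qquad q_an+j\equiv0\pmod{p_{a,j}^2}\tag{3.6}
\]
define one residue class modulo $Q=q_*\prod p_{a,j}^2$, and $L^2<Q\le K^{O(K)}$.

For $n$ in this class, each $n+z_i$ is coprime to $Q$. Indeed, $q_*$ divides $z_i$. And if $p_{a,j}$ divided $n+z_i$, it would divide $q_az_i-j$, which is nonzero and smaller than $L$ in modulus. Consequently
\[
\mu(q_an+q_az_i)=-\mu(n+z_i)=:\ve_i(n)\qquad\text{for every }a,
\]
while $\mu$ vanishes at the other sites of $I_{a,n}=[q_an+1,q_an+q_az_K]$. Thus
\[
M_{I_{a,n}}=\Pi(q_a,g,\ve(n)).
\]

Put $T=\lfloor N/(3q_mQ)\rfloor$, and let $n$ run through the $T$ members of the class in $(QT,2QT]$. Since $z_K<Q$, we have $I_{a,n}\subset(q_aQT,3q_aQT)$, and these $r=mT$ intervals are separated and lie in $[2,N]$. If $C_0$ is large, then $r\ge NK^{-C_0K}$ and $T\ge2000Q$. For each $i$, the number of our $n$ for which $n+z_i$ is not squarefree is at most
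\[
\sum_{p\le\sqrt{3QT},\ p\nmid Q}\Big(\frac T{p^2}+1\Big)\le0.46\,T+\sqrt{3QT}\le\frac T2.
\]
So $\sum_n|\ve(n)|\ge KT/2$. Summing (3.3) over $n$ gives (3.5) with $c_0=1/m$.

If $|E_0|>2$, then $\|A(E)^K\|\ge e^{c_0K}$ near $E_0$. Impose $n+j\equiv0\pmod{p_j^2}$ for $1\le j\le K$, where $p_j$ is the $j$th prime. The modulus is $Q=\prod p_j^2\le K^{O(K)}$. Now use the intervals $[n+1,n+K]$, with $n$ in this class, $QT<n\le2QT$ and $T=\lfloor N/(3Q)\rfloor$.
\end{proof}

\bigskip
\noindent
{\bf (4).} The intervals in Lemma 3 avoid the site $1$. Combining that lemma with Lemma 1 for $s=c_0K/2-3$, we obtain our main estimate.

\begin{proposition}
Every $E_0\notin\mathcal N$ lies in an open interval $J$ such that, for some $c,C_0>0$, all $t$, all large $K$ and all $N\ge K^{C_0K}$,
\[
\mes\{E\in J:\ \log|\psi^t_{N+1}|<NK^{-C_0K}\}\le e^{-cK}.\tag{4.1}
\]
\end{proposition}

Countably many such intervals cover $\mathbb R\setminus\mathcal N$. As $\mathcal N$ is countable, we may work in one of them.

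\begin{proof}[Proof of Theorem 1]
Take $N=2^j$ and $K=K_j=\lceil2c^{-1}\log j\rceil$ in (4.1). The exceptional set has measure at most $j^{-2}$. By the Borel--Cantelli lemma, for almost every $E\in J$ and all large $j$,
\[
\log|\psi_{2^j+1}|\ge2^jj^{-C\log\log j}.\tag{4.2}
\]
Next use Lemma 1 with $r=1$, $I_1=[1,n]$, $n\le N$ and $s=66\log N$. The exceptional set has measure at most $3N^{-3}$, which is summable over the pairs $n\le N$. So for almost every $E\in J$ and all large $l$,
\[
|\psi_l|\ge l^{-67}|\psi_n|\qquad(1\le n\le l).\tag{4.3}
\]
Together, (4.2) and (4.3) give the first bound in (1.3).

For large $n$ define
\[
u_n=\psi_n\sum_{l\ge n}\frac1{\psi_l\psi_{l+1}}.
\]
Then $u_n\psi_{n+1}-u_{n+1}\psi_n=1$, so $u$ extends to a solution of (1.1) independent of $\psi$. In the series for $u_n\psi_n$, the terms with $l\le n^3$ contribute $n^{O(1)}$, by (4.3). The remaining terms contribute $o(1)$, since $|\psi_n|\le e^{O(n)}$ and $|\psi_l|\ge e^{\sqrt l}$. This is the second bound in (1.3).
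\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $\rho_t$ be the spectral measure of $H_t$ for the cyclic vector $\delta_1$. The polynomials $\psi_n^t(E)$, $n\ge1$, are orthonormal for $\rho_t$. Hence $\sum n^{-2}|\psi^t_n|^2$ is $\rho_t$-integrable, and
\[
\psi_n^t=O(n)\qquad\text{for $\rho_t$-almost every }E.\tag{4.4}
\]
The spectral averaging formula \cite{SW} states that $\int\rho_t(Z)\,dt=\mes Z$ for Borel sets $Z$. So for almost every $t$, (1.3) holds $\rho_t$-almost everywhere. At an energy satisfying both (1.3) and (4.4), $\psi^t$ must be a multiple of $u$, and $E$ is an eigenvalue. There are only countably many eigenvalues, so $\rho_t$ is pure point. Every eigenvalue is an atom of $\rho_t$, so every eigenfunction is a multiple of the corresponding $u$. The decay estimate follows on increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem 4]
Let $\kappa_N$ be the normalized counting measure of the zeros of the monic polynomial $\psi^t_{N+1}(E)$. These measures are supported in a fixed compact set. Pass to a subsequence along which $\kappa_N\to\kappa$ weakly, and put $\gamma(E)=\int\log|E-x|\,d\kappa(x)$. By the principle of descent and the envelope theorem (\cite{ST}, Theorems I.6.8 and I.6.9), along this subsequence
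\[
\limsup\frac1N\log|\psi^t_{N+1}(E)|\le\gamma(E)\tag{4.5}
\]
for every $E$, with equality outside a set of zero capacity. Such a set has Hausdorff dimension $0$. From (4.1), (4.5) and Fatou's lemma,
\[
\mes\{E\in J:\gamma(E)<K^{-C_0K}\}\le e^{-cK}.\tag{4.6}
\]

For $A\in\mathbb Z_+$, let $Z_A$ be the set of $E$ such that $\gamma(E)\le0$ and $\kappa([E-s,E+s])\le A\sqrt s$ for all $s>0$. By Vitali's covering lemma, the energies violating the latter condition for every $A$ form a set of zero $\frac12$-dimensional Hausdorff measure. Also $h(x)\le\sqrt x$ for small $x$. So, up to an $h$-null set, the energies where (1.2) fails for $\psi^t$ lie in $\bigcup_AZ_A$.

If $E\in Z_A$ and $|E'-E|\le\eta$, then
\[
\gamma(E')\le\int\log\Big(1+\frac\eta{|E-x|}\Big)d\kappa(x)
\le\int_0^\infty\frac{A\eta\sqrt s}{s(s+\eta)}\,ds=\pi A\sqrt\eta.
\]
Define $\eta$ by $2\pi A\sqrt\eta=K^{-C_0K}$, and let $J'\subset J$ be compact. For large $K$, (4.6) shows that at most $e^{-cK}/\eta$ intervals of a grid of mesh $\eta$ meet $Z_A\cap J'$. Since $\log(1/\eta)\asymp K\log K$,
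\[
e^{-cK}h(\eta)/\eta=\exp\big(-cK+O(K/\log K)\big)\to0.
\]
Thus $Z_A\cap J'$ is $h$-null. The assertion about $\rho_t$ follows from (4.4).
\end{proof}

\bigskip
\noindent
{\bf (5).} We turn to Theorem 3. The idea is to remove the resonances of all words in $\{0,\pm1\}$ at once, and to charge the remaining losses to large prime squares. Put
\[
\Gamma=5000,\qquad y=10^6,\qquad d_0=\lfloor(\log|\lambda|)/(7\Gamma)\rfloor,
\]
and take $|\lambda|$ so large that $d_0>y^2$.

Let $\mathcal B$ be the set of $E$ lying within $e^{-d_0-2d}$ of an eigenvalue of the $d\times d$ matrix $\Delta+\lambda\omega$, for some $d\ge1$ and $\omega\in\{0,\pm1\}^d$. Then
\[
\mes\mathcal B\le2e^{-d_0}\sum_{d\ge1}d\,3^de^{-2d}\le3e^{-d_0}\le|\lambda|^{-c}.
\]
Fix $E\notin\mathcal B$ and $V=\lambda\mu$. Every entry of $(E-H_I)^{-1}$ is bounded by $e^{d_0+2|I|}$. For $x\in I=[a,b]$, expansion of the determinant gives
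\[
P_I=P_{I_-}P_{I_+}D_I(x),\qquad D_I(x)=E-V_x-m_--m_+,\tag{5.1}
\]
where $m_+=P_{[x+2,b]}/P_{[x+1,b]}$ and $m_-=P_{[a,x-2]}/P_{[a,x-1]}$, with $m_\pm=0$ if $I_\pm$ is empty. Up to sign, $1/P_I$, $1/D_I(x)$ and the nonzero $m_\pm$ are resolvent entries. Therefore
\[
|P_I|,\ |D_I(x)|\ge e^{-d_0-2|I|},\qquad|m_\pm|\le e^{d_0+2|I|}.\tag{5.2}
\]

Let $p(n)$ be the largest prime whose square divides $n$, with $p(n)=1$ for squarefree $n$. Define
\[
w_d(n)=\begin{cases}\min\big(p(n)^{1/2},d^{1/4}\big)&\text{if }p(n)>y,\\0&\text{otherwise,}\end{cases}
\qquad W(I)=\sum_{n\in I}w_{|I|}(n).
\]
Note that $w_d(n)$ is nondecreasing in $d$.

\begin{lemma}
For every interval $I\subset\mathbb Z_+$ of length $d\ge d_0$,
\[
\log|P_I|\ge\Gamma\big(d-W(I)\big)+7d_0.\tag{5.3}
\]
\end{lemma}

\begin{proof}
First let $d\le6d_0$. If $|E-V_x|\ge|\lambda|/2$ for some $x\in I$, then (5.1) and (5.2) give
\[
\log|P_I|\ge\log(|\lambda|/4)-14d_0\ge6\Gamma d_0+7d_0,
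\]
which suffices. Otherwise $|E|<|\lambda|/2$, because $I$ contains a multiple of $4$, and so $\mu$ vanishes on all of $I$. At most $0.46d+y\le d/2$ sites of $I$ are divisible by the square of a prime $p\le y$. Thus $W(I)\ge\sqrt y\,d/2=500d$, and (5.3) follows from (5.2).

Now let $d>6d_0$ and assume (5.3) for shorter intervals. Call $x\in I$ central if $d/3\le|I_\pm|\le2d/3$. For central $x$, (5.1) and the induction hypothesis give
\[
\log|P_I|\ge\Gamma\big(d-1-W(I_-)-W(I_+)\big)+14d_0+\log|D_I(x)|.\tag{5.4}
\]

Suppose $W(I)>d/100$, and take any central $x$. The sites with $p(n)\le\sqrt d$ contribute to $W(I)$ at most
\[
\sum_{y<p\le\sqrt d}p^{1/2}\,\frac{2d}{p^2}\le\frac{4d}{\sqrt y}\le\frac d{200}.
\]
The other sites therefore contribute at least $d/200$. Their weights in $I_\pm$ are at most $(2/3)^{1/4}<0.91$ times their weights in $I$. Hence $W(I)-W(I_-)-W(I_+)\ge d/2500$. This gains $2d$ in (5.4). Since $\log|D_I(x)|\ge-d_0-2d$ and $d_0\ge\Gamma$, we get (5.3).

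Suppose instead that $W(I)\le d/100$. By the one-sided maximal inequality, at most $4W(I)\le d/25$ sites $x$ admit an interval $[x+1,x+l]$ or $[x-l,x-1]$ in $I$ on which $w_d$ has sum greater than $l/2$. Choose a central $x$ admitting none. By the induction hypothesis, the determinants of all these intervals with $l\ge d_0$ have modulus at least $e^{10l}$.

Since (2.1) has determinant $1$,
\[
\frac{P_{[x+2,x+l+1]}}{P_{[x+1,x+l+1]}}-\frac{P_{[x+2,x+l]}}{P_{[x+1,x+l]}}
=\frac1{P_{[x+1,x+l]}P_{[x+1,x+l+1]}},
\]
and similarly on the left. Summing over $l\ge d_0$ gives
\[
|D_I(x)-D_{[x-d_0,x+d_0]}(x)|\le2\sum_{l\ge d_0}e^{-20l}.
\]
By (5.2), $|D_{[x-d_0,x+d_0]}(x)|\ge e^{-5d_0-2}$. So $|D_I(x)|\ge e^{-6d_0}$. As $W(I_-)+W(I_+)\le W(I)$, (5.4) again implies (5.3).
\end{proof}

Finally,
\[
W([1,N])\le\sum_{p>y}p^{1/2}N/p^2\le N/2.
\]
Lemma 4 gives $\log|\psi_{N+1}|\ge\Gamma N/2$ for all $N\ge d_0$, which is the first assertion of Theorem 3. The second follows from (1.3) and the proof of Theorem 2.

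\bigskip
\noindent
{\bf (6).} The arguments apply to other multiplicative functions, for instance the indicator $\mu^2$ of the squarefree integers.

\begin{theorem}
Theorems 1--4 hold with $\mu$ replaced by any real multiplicative function $f$ with $|f|=\mu^2$.
\end{theorem}

Indeed, $f$ is constant on some infinite set of primes, and we choose $q_1,\dots,q_m$ from that set. Nothing else changes.

Without multiplicativity, exponential localization can fail.

\begin{theorem}
If $|\lambda|$ is small enough, there is $f:\mathbb Z_+\to\{0,\pm1\}$ with $|f|=\mu^2$ such that Theorems 1 and 2 hold for $\Delta+\lambda f$, but
\[
\liminf_{n\to\infty}\frac1n\log\|M_{[1,n]}(E)\|=0\qquad\text{for every }E\in[1,\tfrac32].\tag{6.1}
\]
\end{theorem}

As $\det M_{[1,n]}=1$, no nonzero solution at these energies decays exponentially, although they belong to the essential spectrum. Such an $f$ satisfies the hypothesis of Theorem 2 in \cite{B1}, so the upper limit in that theorem cannot be replaced by a lower limit.

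\begin{proof}
For each of countably many $J$, the proof of Theorem 1 used the values of $\mu$ only on the intervals from Lemma 3 with $N=2^j$, $K=K_j$ and $j$ large. These lie in $[c_JN,N]$ for some $c_J>0$ and have total length $O(N/K_j)$. Their union over $j$ thus has density zero. By a diagonal argument, one set $S$ of density zero contains all but finitely many points of each such union. Theorems 1 and 2 hold whenever $f=\mu$ on $S$. We choose the remaining signs to obtain (6.1).

Fix $E=2\cos k\in[1,\frac32]$ and use the coordinates (3.1). Let $|M|$ be the Hilbert--Schmidt norm of $M\in SL_2(\mathbb R)$, and put $\sigma(M)=2(MM^T)_{12}/|M|^2\in[-1,1]$. Then
\[
|B_\ve M|^2\le(1+\ve\beta\sigma(M)+\beta^2)|M|^2.\tag{6.2}
\]
If $|M|\ge2$, then $\sigma(R_\theta M)=\alpha\sin(2\theta+\varphi)$ for some $\varphi$ and some $\alpha\ge\sqrt3/2$. Since $\sin2k\ge\sqrt3/2$, it follows that $|\sigma(M)|+|\sigma(R_kM)|\ge3/4$. Also $\sigma(R_kB_\ve M)=\sigma(R_kM)+O(\beta)$.

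Call a site free if it is squarefree and not in $S$. On a block of $r$ consecutive sites, start from the identity matrix, and at each free site choose the sign that makes the linear term in (6.2) nonpositive. For small $\lambda$ we have $|\beta|\le1/16$, and the following hold.
\begin{itemize}
\item A site outside $S$ increases $\log|M|^2$ by at most $\beta^2$, and a site in $S$ by at most $1$.
\item If $|M|\ge2$, two consecutive free sites decrease $\log|M|^2$ by at least $|\beta|/2$.
\end{itemize}

For a large parameter $z$, let $\mathcal P$ be the set of $n\equiv1\pmod4$ such that $p^2\nmid n(n+1)$ for all $p\le z$. It is periodic, with density at least $1/8$. Let $\mathcal D$ consist of $S$ and those $n\in\mathcal P$ for which $n$ and $n+1$ are not both free. Its upper density is at most $2/z$.

Consider the $l$ sites of a block $I$ after the last moment at which $|M|<2$. Apart from the first site, they contain at least $l/8-O_z(1)-|\mathcal D\cap I|$ disjoint pairs of consecutive free sites. Since $\beta^2l\le|\beta|l/16$, we obtain
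\[
\log\|M_I(E)\|\le O_z(1)+|\mathcal D\cap I|.\tag{6.3}
\]
There are finitely many words of length $r$. So, with the same signs, (6.3) persists on a neighborhood $U$ of $E$ that does not depend on the block.

Given $\delta>0$, choose $z$ and then $r$ large. Whatever the values of $f$ up to some $N_0$, filling the subsequent blocks in this way gives $\log\|M_{[1,N]}\|\le\delta N$ throughout $U$ once $N$ is large. For each $\delta=1,\frac12,\frac13,\dots$, cover $[1,\frac32]$ by finitely many such neighborhoods. Treating all of them in succession, on sufficiently long stretches, defines $f$ and proves (6.1).
\end{proof}

\end{document}
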